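\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Gs}{\Gamma^{*}}
\DeclareMathOperator{\inte}{int}

\title{Hamilton cycles in pseudorandom graphs: a short proof of resilience}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov extended Dirac's theorem to sparse graphs without overly dense parts. In particular, they showed that a spanning subgraph of an $(n,d,\lambda)$-graph with minimum degree at least $(\frac12+\gamma)d$ is Hamiltonian once $d/\lambda$ exceeds a constant depending on $\gamma$. Their proof combines the sparse regularity lemma with sorting networks, the extendability method and rotations of linear forests.

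We give a short, self-contained proof that uses only P\'osa rotations of a single path and the pigeonhole principle. It shows more generally that a large $n$-vertex graph is Hamiltonian if every vertex set $X$ has at least $\min\{C|X|,(\frac12+\alpha)n\}$ neighbours, where $C=C(\alpha)$. This criterion also reproves the Hamiltonicity of $C$-expanders. With the help of standard tools, it yields the packing and covering theorems of the same six authors as well.
\end{abstract}

\section{Introduction}

By a theorem of Dirac~\cite{Dirac}, minimum degree $n/2$ forces a graph on $n\ge3$ vertices to have a Hamilton cycle, that is, a cycle through every vertex. The proof is a few lines long: the two ends of a Hamilton path have so many neighbours that the path can be closed up. In sparse graphs the basic tool is the rotation technique of P\'osa~\cite{Posa}, invented for random graphs, which turns one path into many paths with different ends.

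For deterministic sparse graphs, progress was much slower. An \emph{$(n,d,\lambda)$-graph} is an $n$-vertex $d$-regular graph whose adjacency eigenvalues, other than the largest, lie in $[-\lambda,\lambda]$. Krivelevich and Sudakov~\cite{KS} conjectured that such a graph is Hamiltonian whenever $d/\lambda$ is at least a large constant. Following partial results in~\cite{KS,HKS,GMS}, the conjecture was proved by Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS}. Their theorem covers all \emph{$C$-expanders} with $C$ large. These are the graphs on $n\ge3$ vertices in which each set $X$ of size at most $n/(2C)$ has at least $C|X|$ neighbours outside $X$, and any two disjoint sets of size at least $n/(2C)$ are joined by an edge. More recently, Brada\v{c} and Janzer~\cite{BJ} and M\"uyesser~\cite{Muyesser} treated regular graphs with a much smaller spectral gap, provided that the degree is at least polylogarithmic.

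\subsection{Resilience}

A sparse version of Dirac's theorem should say that Hamiltonicity survives the deletion of almost half of the edges at each vertex. Sudakov and Vu~\cite{SV} proved this for $(n,d,\lambda)$-graphs with $d/\lambda\ge\log^2n$, and Lee and Sudakov~\cite{LS} proved it for $G(n,p)$ with $p\gg\log n/n$. Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov~\cite{Source} reached constant $d/\lambda$. They needed only the following upper bound on edge counts, in which $e(U,W)$ counts the pairs in $U\times W$ that form an edge.

\begin{definition}[\cite{Source}]\label{def:sparse}
A graph on $n$ vertices is \emph{$(\eta,\beta,p)$-sparse} if
\[e(U,W)\le(1+\beta)p\max\{\eta n,|U|\}|W|\]
whenever $U$ and $W$ are vertex sets, possibly overlapping, with $\eta pn\le|U|\le|W|$.
\end{definition}

Our aim is a simple proof of their main theorem and of its spectral consequence.

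\begin{theorem}[\cite{Source}]\label{thm:resilience}
Given $0<\gamma<1/2$, there are $\beta,\eta>0$ and $d_0$ such that, for all $n>d\ge d_0$, every $n$-vertex $(\eta,\beta,d/n)$-sparse graph $G$ with $\delta(G)\ge(1/2+\gamma)d$ is Hamiltonian.
\end{theorem}

\begin{theorem}[\cite{Source}]\label{thm:spectral}
Given $\gamma>0$, there is $C>0$ such that, if $d/\lambda\ge C$, then every spanning subgraph $G$ of an $(n,d,\lambda)$-graph with $\delta(G)\ge(1/2+\gamma)d$ is Hamiltonian.
\end{theorem}

The proof in~\cite{Source}, which is the only earlier one we know of, uses the sparse regularity lemma to split $G$ into balanced bipartite expanders. It then carries out a bipartite version of the whole argument of~\cite{DMMPS}, embedding a sorting network by the extendability method and rotating linear forests while controlling the lengths of their paths. We need none of these steps. Instead we prove the following criterion from scratch. Here $\Gamma_G(X)$ is the set of all vertices with a neighbour in $X$.

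\begin{theorem}\label{thm:criterion}
Given $0<\alpha<1/2$, there is $C$ such that a graph $G$ on $n\ge C$ vertices is Hamiltonian whenever
\[|\Gamma_G(X)|\ge\min\{C|X|,(1/2+\alpha)n\}\qquad\text{for all }X\subset V(G).\]
\end{theorem}

Two disjoint cliques show that $\alpha$ cannot be $0$. Theorem~\ref{thm:resilience} follows from Theorem~\ref{thm:criterion} by a single edge count. The resulting constant in Theorem~\ref{thm:spectral} is doubly exponential in a power of $1/\gamma$, whereas the one in~\cite{Source} is of tower type. Theorem~\ref{thm:criterion} also contains the Hamiltonicity of $C$-expanders. Indeed, a $C$-expander is complete if $n\le2C$, and otherwise each set of more than $n/(2C)$ vertices has at least $(1-2/C)n$ neighbours.

\subsection{Packing and covering}

A $d$-regular graph has at most $d/2$ edge-disjoint Hamilton cycles, and at least $d/2$ Hamilton cycles are needed to cover its edges. Extending work of Ferber, Kronenberg and Long~\cite{FKL}, the authors of~\cite{Source} showed that both bounds are nearly attained under the sparsity condition. Our method gives a short proof of these results too.

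\begin{theorem}[\cite{Source}]\label{thm:packcover}
Given $\eps>0$, there are $\beta,\eta,\gamma>0$ and $d_0$ such that, for all $n>d\ge d_0$, every $n$-vertex $(\eta,\beta,d/n)$-sparse graph $G$ with all degrees between $(1-\gamma)d$ and $(1+\gamma)d$ has
\begin{enumerate}[label=\upshape(\roman*)]
\item at least $(1-\eps)d/2$ edge-disjoint Hamilton cycles, and
\item a family of at most $(1+\eps)d/2$ Hamilton cycles that covers $E(G)$.
\end{enumerate}
\end{theorem}

\subsection{Brief proof overview and organization}

\paragraph{Resilience}
An edge-maximal counterexample to Theorem~\ref{thm:criterion} has a Hamilton path. We look for sets $A$ and $B$ of linear size such that every $a\in A$ is joined to every $b\in B$ by a Hamilton path, and all these paths run through most vertices in the same way. As $A$ and $B$ each have more than $n/2$ neighbours, Dirac's argument then closes one of the paths.

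Such sets are easy to find if the two ends can be rotated inside two small disjoint \emph{windows}, each made of boundedly many subpaths. The difficulty is to get the ends into the windows. This may take about $\log n$ rotations, which can cut the windows into an unbounded number of pieces.

The new idea is to first \emph{freeze} a subpath, one vertex at a time (Lemma~\ref{lem:freeze}). We keep a subpath $M$ such that both ends can be rotated to linearly many places without touching $M$. These rotations do not break the edges leaving $M$ either. We may therefore extend $M$ by one vertex and use the old rotations to move the ends to places from which they can avoid the longer subpath. When $M$ has grown to about half of the path, we choose the windows inside $M$ (Lemma~\ref{lem:windows}). Each end then enters its window by breaking just one edge of $M$.

The supporting ideas are known, although we prove everything that we use about them. Lemma~\ref{lem:posa} is a form of P\'osa's lemma~\cite{Posa}. Sets that expand into their own interior, and the device of stopping when an end first enters such a set, are taken from~\cite{DMMPS}; our Lemmas~\ref{lem:core} and~\ref{lem:move} are single-path versions of Lemmas~2.5 and~3.6 there. Pigeonholing on the order and direction of unbroken pieces of a path is used in~\cite{KS,HKS}, among other places. Protecting prescribed edges by never pivoting at their vertices appears in~\cite{GKS}.

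\paragraph{Packing and covering}
For packing we follow the scheme of~\cite{FKL}. We split the graph into parts, each with its own small reserved vertex set, and complete linear forests to Hamilton cycles through that set. For covering we extend the leftover matchings to Hamilton cycles, as in~\cite{GKS,Source}. In both cases the cycles come from a version of Theorem~\ref{thm:criterion} with a prescribed matching.

\medskip
Section~\ref{sec:tools} contains the preliminaries. We prove the criterion in Section~\ref{sec:criterion}, deduce Theorems~\ref{thm:resilience} and~\ref{thm:spectral} in Section~\ref{sec:resilience}, and deduce Theorem~\ref{thm:packcover} in Section~\ref{sec:packing}.

\section{Tools and preliminaries}\label{sec:tools}

We write $[k]=\{1,\dots,k\}$, and $a=b\pm c$ means $|a-b|\le c$. The notation $a\ll b$ means that $a$ is chosen small enough in terms of $b$. The number of neighbours of $v$ in a set $S$ is $d_G(v,S)$. An edge is \emph{inside} $S$ if both of its vertices lie in $S$. For a set $F$ of vertex pairs, $V(F)$ is their union, and $G+F$ is $G$ with these pairs added as edges. A \emph{linear forest} is a graph whose components are paths, possibly single vertices.

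\subsection{Expansion from sparsity}

We use Definition~\ref{def:sparse} only through the next lemma.

\begin{lemma}\label{lem:sparse}
Let $G$ be an $n$-vertex $(\eta,\beta,d/n)$-sparse graph with $d>0$ and $\beta\le1$, and let $c>2\eta$. If $X,T\subset V(G)$ and every vertex of $X$ has at least $cd$ neighbours in $T$, then
\[|T|\ge\min\Big\{\frac{c|X|}{2\eta},\frac{cn}{1+\beta}\Big\}.\]
\end{lemma}
\begin{proof}
Suppose not. Then $X\ne\emptyset$, so $|T|\ge cd$. Take $Y\subset X$ of size $\min\{|X|,|T|\}$. Both $|X|$ and $|T|$ exceed $2\eta|T|/c$, so $|Y|>2\eta|T|/c\ge\eta d$. Sparsity now gives the contradiction
\[cd|Y|\le e(Y,T)\le\max\Big\{2\eta d|T|,\ \frac{(1+\beta)d|Y||T|}{n}\Big\}<cd|Y|.\qedhere\]
\end{proof}

\subsection{Probabilistic estimates and edge decompositions}

The following standard results are needed only for packing and covering.

\begin{lemma}[Hoeffding's inequality~\cite{Hoeffding}]\label{lem:hoeffding}
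If $Y$ is a sum of at most $N$ independent random variables with values in $[0,2]$, then $\mathbb P(|Y-\mathbb EY|\ge t)\le2e^{-t^2/(2N)}$ for all $t>0$.
\end{lemma}

\begin{lemma}[Local lemma, see~\cite{AS}]\label{lem:lll}
Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but at most $D$ of the others. If $ep(D+1)\le1$, then with positive probability none of them occurs.
\end{lemma}

\begin{theorem}[Vizing~\cite{Vizing}; Alon~\cite{Alon}]\label{thm:decomp}
The edges of a graph with maximum degree at most $\Delta$ can be partitioned into at most $\Delta+1$ matchings. If $1/\Delta\ll\theta$, they can also be partitioned into at most $(1/2+\theta)\Delta$ linear forests.
\end{theorem}

\section{Hamilton cycles from expansion}\label{sec:criterion}

This section proves Theorem~\ref{thm:criterion}. With no extra work, the cycle can be made to contain a prescribed matching $F$. A reader interested only in resilience may take $F=\emptyset$.

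\begin{theorem}\label{thm:matching}
Given $0<\alpha<1/2$, there is a positive integer $C=C(\alpha)$ with the following property. Let $G$ be a graph on $n\ge C$ vertices, and let $F$ be a set of disjoint pairs of its vertices. If
\begin{equation}\label{eq:expansion}
|\Gamma_G(X)\setminus V(F)|\ge\min\{C|X|,(1/2+\alpha)n\}\qquad\text{for all }X\subset V(G),
\end{equation}
then $G+F$ has a Hamilton cycle containing $F$.
\end{theorem}

Let $q=\lceil2/\alpha\rceil$, let $r$ be the least integer with $(1-1/q)^r\le\alpha$, and put
\[k=\lceil100r^2/\alpha\rceil,\qquad K=q^k,\qquad\ell=2K+4,\qquad C=k\cdot2^\ell\ell!.\]
For the rest of the section, suppose that $G$ and $F$ form a counterexample. Write $V=V(G)$ and $\Gs(X)=\Gamma_G(X)\setminus V(F)$. We call $X$ \emph{large} if $|X|\ge n/C$, so that $|\Gs(X)|\ge(1/2+\alpha)n$ for every large $X$. Let $s=\lceil rn/k\rceil$. Sets of size $s$ are large, and $n\ge C$ implies
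\begin{equation}\label{eq:constants}
21rs\le\alpha n/4\qquad\text{and}\qquad rK\le\alpha n/100.
\end{equation}

Adding edges preserves~\eqref{eq:expansion}. So we may assume that $F\subset E(G)$, and that $G$ is edge-maximal without a Hamilton cycle containing $F$. The complete graph has such a cycle, so $G$ has a non-edge, and by maximality $G$ has a Hamilton path containing $F$. From now on, \emph{Hamilton path} always means a Hamilton path of $G$ containing $F$.

\subsection{Rotations and cores}

Let $P=v_1\dots v_n$ be a Hamilton path and let $v_i\in\Gs(\{v_1\})$. The \emph{rotation} of the end $v_1$ with \emph{pivot} $v_i$ deletes the edge $v_{i-1}v_i$ and adds $v_1v_i$. The result is the path $v_{i-1}\dots v_1v_i\dots v_n$, which still contains $F$ because $v_i\notin V(F)$. Thus one end moves from $v_1$ to $v_{i-1}$ and the other stays fixed. We allow $i=2$, in which case nothing changes.

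The \emph{interior} $\inte_P(U)$ of a set $U$ consists of the vertices of $U$ all of whose neighbours on $P$ lie in $U$. The rotation above is \emph{inside $U$} if $v_1\in U$ and $v_i\in\inte_P(U)$. Two facts follow from the definitions.
\begin{enumerate}[label=\upshape\textbf{A\arabic*}]
\item\label{A1} A rotation inside $U$ keeps the moving end in $U$ and changes only edges inside $U$. Hence it preserves the interior of $U$ and the interior of every set disjoint from $U$.
\item\label{A2} Any rotation removes at most one vertex from the interior of any set $S$, since a removed vertex must be the only vertex of the added edge that lies in $S$.
\end{enumerate}

\begin{definition}
A set $U\subset V$ is a \emph{$t$-core} of a Hamilton path $P$ if
\[|\Gs(X)\cap\inte_P(U)|\ge t|X|\]
for every $X\subset U$ with $|X|\le s$, and also for every $X\subset V$ with $|X|=s$.
\end{definition}

If the path changes and the interior of a $t$-core loses at most one vertex, then that set is a $(t-1)$-core of the new path. The next three lemmas let us find a core, rotate inside it, and move an end from one core to another. In each of them, $P$ is a Hamilton path.

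\begin{lemma}\label{lem:core}
Let $W\subset V$. If $|\Gs(X)\cap\inte_P(W)|\ge21s$ for every $X\subset V$ of size $s$, then $W$ contains a $7$-core of $P$.
\end{lemma}
\begin{proof}
Choose a largest set $B\subset W$, possibly empty, with
\[|B|\le2s\qquad\text{and}\qquad|\Gs(B)\cap\inte_P(W\setminus B)|\le7|B|,\]
and let $U=W\setminus B$. Removing $B$ costs $W$ at most $3|B|\le6s$ interior vertices, so $|\Gs(X)\cap\inte_P(U)|\ge15s$ for every $X\subset V$ of size $s$. Since $15s>7|B|$, it follows that $|B|<s$. If some $X\subset U$ with $|X|\le s$ had $|\Gs(X)\cap\inte_P(U)|<7|X|$, then $B\cup X$ would contradict the choice of $B$. Hence $U$ is a $7$-core.
\end{proof}

\begin{lemma}\label{lem:posa}
If an end $x$ of $P$ lies in a $4$-core $U$ of $P$, then there are more than $s$ vertices to which $x$ can be moved by a sequence of rotations inside $U$.
\end{lemma}
\begin{proof}
Let $A\subset U$ be the set of these vertices, including $x$. It suffices to show that
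\[\Gs(A)\cap\inte_P(U)\subset A\cup\Gamma_P(A),\]
because the right side has size at most $3|A|$, and the definition of a $4$-core then forces $|A|>s$.

Suppose that $z$ belongs to the left side but not to the right side. Take $a\in A$ adjacent to $z$ in $G$, and move $x$ to $a$ by rotations inside $U$. Each edge deleted on the way contains a vertex of $A$, namely the new end, while no edge of $P$ at $z$ contains one. So $z$ still has the same neighbours on the path as it had on $P$. By~\ref{A1}, the rotation with pivot $z$ is inside $U$. It puts one of these neighbours in $A$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:move}
Let $U$ and $U'$ be $4$-cores of $P$, and let $x\in U$ be an end of $P$. Then $x$ can be moved into $U'$ by rotations, with the other end fixed, so that the following hold.
\begin{enumerate}[label=\upshape(\roman*)]
\item All deleted edges are inside $U$, with the possible exception of one edge inside $U'$.
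\item If $S=U'$, or $S=U$, or $S\cap U=\emptyset$, then the interior of $S$ loses at most one vertex.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:posa}, rotations inside $U$ can move $x$ to any vertex of some set of size $s$. As $U'$ is a core, this set contains a vertex $a$ for which there is some $z\in\Gs(\{a\})\cap\inte_P(U')$. Perform the rotations leading to $a$ and then the rotation with pivot $z$, but stop as soon as the moving end lies in $U'$. In particular, do nothing if $x\in U'$.

Consider a rotation whose old and new ends both lie outside $U'$. Just before it, the pivot is next to the new end on the path, so the pivot is not in the interior of $U'$. Neither is the old end. Thus the added edge avoids the interior of $U'$, and this interior loses nothing.

Consequently, if we reach $a$ and have not stopped, then $z$ is still in the interior of $U'$. The rotation with pivot $z$ then deletes an edge inside $U'$ and moves the end into $U'$. So the end always arrives in $U'$, and (i) holds. Only the last rotation performed can remove a vertex from the interior of a set $S$ as in (ii): we have just seen this for $S=U'$, and for the other sets it follows from~\ref{A1}. Now~\ref{A2} gives (ii).
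\end{proof}

\subsection{Freezing a long subpath}

The following lemma is the key step of the proof.

\begin{lemma}\label{lem:freeze}
For every integer $0\le m\le n/2$, there are a Hamilton path $P$, a subpath $M$ of $P$ with $m$ vertices, and a $5$-core $U$ of $P$ that contains both ends of $P$ and is disjoint from $M$.
\end{lemma}
\begin{proof}
We use induction on $m$. For $m=0$, take any Hamilton path and $U=V$, which is a $5$-core by~\eqref{eq:expansion} and~\eqref{eq:constants}.

Let $m\ge1$, and let $P$, $M$ and $U$ be given for $m-1$. Extend $M$ by one vertex to a subpath $M'$ of $P$, and let $W=V\setminus V(M')$. At most $n/2+2$ vertices lie outside $\inte_P(W)$, so every set $X$ of size $s$ satisfies
\[|\Gs(X)\cap\inte_P(W)|\ge\alpha n-2\ge21s.\]
By Lemma~\ref{lem:core}, there is a $7$-core $U'\subset W$ of $P$.

Move one end into $U'$ by Lemma~\ref{lem:move}. Afterwards $U'$ is a $6$-core, and $U$ is a $4$-core that still contains the other end. So we can apply Lemma~\ref{lem:move} again to move that end into $U'$. Now $U'$ is a $5$-core containing both ends.

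Every deleted edge was inside $U$ or inside $U'$. Every edge of $M'$ has a vertex in $M$, which is disjoint from both $U$ and $U'$. Hence $M'$ is a subpath of the new path, and the induction step is complete.
\end{proof}

\subsection{Two small windows}

Next we find two cores inside the frozen subpath. A single short subpath need not contain a core, so we use unions of several.

\begin{lemma}\label{lem:windows}
Let $M$ be a subpath of a Hamilton path $P$ with $m=K\lfloor n/(2K)\rfloor$ vertices, and cut $M$ into $K$ subpaths of equal order. Then there are disjoint sets $W_1,W_2$ of size at most $\alpha n/4$, each of which is a union of some of these subpaths and contains a $7$-core of $P$.
\end{lemma}
\begin{proof}
Index the $K$ subpaths by the vectors in $[q]^k$. For $i\in[k]$ and $j\in[q]$, let $W_{i,j}$ be the set of vertices on subpaths whose index has $i$th coordinate $j$. Then $|W_{i,j}|=m/q\le\alpha n/4$. We are done if, for some $i$, both $W_{i,1}$ and $W_{i,2}$ contain a $7$-core.

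Otherwise, for each $i\in[k]$, Lemma~\ref{lem:core} gives $T_i\in\{W_{i,1},W_{i,2}\}$ and a set $X_i$ of size $s$ with $|\Gs(X_i)\cap\inte_P(T_i)|<21s$. At most $2K$ vertices of $T_i$ are not interior, so $|\Gs(X_i)\cap T_i|\le21s+2K$. If $c(v)$ is the number of indices $i$ with $v\in X_i$, then
\[\sum_{I\subset[k],\,|I|=r}\Big|\bigcap_{i\in I}X_i\Big|=\sum_{v\in V}\binom{c(v)}{r}\ge\sum_{v\in V}\big(c(v)-r+1\big)=ks-(r-1)n\ge n.\]
So for some $I$ of size $r$, the set $X=\bigcap_{i\in I}X_i$ has at least $n/2^k$ vertices and is therefore large. As $m>n/2-K$, this gives $|\Gs(X)\cap V(M)|>\alpha n-K$.

On the other hand, the sets $T_i$ with $i\in I$ are defined by different coordinates, so they cover all but $(1-1/q)^rm\le\alpha n/2$ vertices of $M$. By~\eqref{eq:constants},
\[|\Gs(X)\cap V(M)|\le r(21s+2K)+\alpha n/2<\alpha n-K,\]
a contradiction.
\end{proof}

\subsection{Closing the cycle}

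\begin{proof}[Proof of Theorem~\ref{thm:matching}]
Apply Lemma~\ref{lem:freeze} with $m=K\lfloor n/(2K)\rfloor$ to get a Hamilton path with a subpath $M$ and a $5$-core $U$. Lemma~\ref{lem:windows} gives sets $W_1,W_2\subset V(M)$ and $7$-cores $U_i\subset W_i$, all disjoint from $U$. By Lemma~\ref{lem:move}, move one end from $U$ into $U_1$. Then $U$ is a $4$-core and $U_1,U_2$ are $6$-cores, so we can move the other end from $U$ into $U_2$. Call the resulting path $P$. Both $U_1$ and $U_2$ are $5$-cores of $P$, and at most two edges of $M$ have been deleted.

Let $W_0=V\setminus(W_1\cup W_2)$, and call an edge of $P$ a \emph{link} if it joins two different sets among $W_0,W_1,W_2$. The graphs $P[W_1]$ and $P[W_2]$ have at most $K+2$ components in total, so there are at most $2K+4=\ell$ links.

\begin{claim}\label{cl:product}
There are large sets $A\subset W_1$ and $B\subset W_2$, and Hamilton paths $P_{ab}$ directed from $a$ to $b$ for all $a\in A$ and $b\in B$, such that all these paths have the same directed edges inside $W_0$.
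\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:product}]
By~\ref{A1}, every path obtained from $P$ by rotations inside $U_1$ or $U_2$ has the same links as $P$ and the same undirected edges inside $W_0$. Moreover, $U_1$ and $U_2$ are $5$-cores of it. Direct such a path from its end in $W_1$ to its end in $W_2$. Its \emph{type} is the order in which it traverses the links, together with their directions. There are at most $2^\ell\ell!$ types. Deleting the links cuts the path into \emph{segments}, each contained in one $W_i$. The type determines the first and last vertex of each segment, apart from the two ends of the whole path.

Rotate the first end of $P$ inside $U_1$. By Lemma~\ref{lem:posa} and the pigeonhole principle, we obtain paths $P_a$, $a\in A$, all of one type, where $P_a$ starts at $a$ and $|A|\ge s/(2^\ell\ell!)\ge n/C$. Fix $a_0\in A$ and rotate the last end of $P_{a_0}$ inside $U_2$. In the same way we obtain a large set $B$ and paths $Q_b$ from $a_0$ to $b$, $b\in B$, which share a type. This type may differ from that of $P_{a_0}$. The paths $Q_b$ have the same segments in $W_0$, with the same first vertices, so they have the same directed edges inside $W_0$.

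Let $a\in A$ and $b\in B$. Up to direction, the segments of $Q_b$ in $W_1$ are those of $P_{a_0}$. Since $P_a$ has the type of $P_{a_0}$, each of these segments has a counterpart in $P_a$ with the same ends, except that the counterpart of the first segment starts at $a$ instead of $a_0$. The counterparts partition $W_1$ and contain all edges of $F$ inside $W_1$. Replace each segment of $Q_b$ in $W_1$ by its counterpart. This gives a Hamilton path $P_{ab}$ from $a$ to $b$ that agrees with $Q_b$ outside $W_1$, including directions.
\end{proof}

Write one of the paths from the claim as $v_1\dots v_n$. Since $A$ and $B$ are large, at most $(1/2-\alpha)n$ indices $i\in[n-1]$ have $v_{i+1}\notin\Gs(A)$, and at most $(1/2-\alpha)n$ have $v_i\notin\Gs(B)$. For at most $2|W_1\cup W_2|\le\alpha n$ indices, the edge $v_iv_{i+1}$ is not inside $W_0$. As $(1-\alpha)n<n-1$, some index $i$ is of none of these three kinds.

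Choose $a\in A$ adjacent to $v_{i+1}$ and $b\in B$ adjacent to $v_i$. By the claim, $P_{ab}$ has the form $a\dots v_iv_{i+1}\dots b$. Deleting $v_iv_{i+1}$ and adding $av_{i+1}$ and $bv_i$ turns it into a Hamilton cycle. This cycle contains $F$ because $v_i\notin V(F)$, which contradicts the choice of $G$.
\end{proof}

\section{Resilience}\label{sec:resilience}

It remains to check that the graphs in Theorems~\ref{thm:resilience} and~\ref{thm:spectral} satisfy the criterion.

\begin{proof}[Proof of Theorem~\ref{thm:resilience}]
Take $C=C(\gamma/2)$ from Theorem~\ref{thm:matching}, and let $\beta=\gamma/2$, $\eta=1/(4C)$ and $d_0=C$. For any $X\subset V(G)$, Lemma~\ref{lem:sparse} with $c=1/2+\gamma$ and $T=\Gamma_G(X)$ gives
\[|\Gamma_G(X)|\ge\min\Big\{C|X|,\frac{1/2+\gamma}{1+\gamma/2}\,n\Big\}\ge\min\{C|X|,(1/2+\gamma/2)n\}.\]
As $n>d_0=C$, Theorem~\ref{thm:matching} with $F=\emptyset$ shows that $G$ is Hamiltonian.
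\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
We may assume that $\gamma<1/2$. Take $\beta,\eta,d_0$ from Theorem~\ref{thm:resilience}, and let $C=\max\{d_0,1/(\beta\eta)\}$. The expander mixing lemma~\cite[Theorem~2.11]{KSsurvey} states that $e(U,W)=d|U||W|/n\pm\lambda\sqrt{|U||W|}$ for all vertex sets $U,W$ of an $(n,d,\lambda)$-graph. If $|U|\le|W|$, the error term is at most $\lambda|W|\le\beta\eta d|W|$. So the host graph is $(\eta,\beta,d/n)$-sparse, and so is its spanning subgraph $G$. A graph with an edge has an eigenvalue at most $-1$, so $\lambda\ge1$ and $d\ge C\ge d_0$. Thus Theorem~\ref{thm:resilience} applies.
\end{proof}

\section{Packing and covering}\label{sec:packing}

We now use the prescribed matching in Theorem~\ref{thm:matching}. For packing, its edges stand for the paths of a linear forest. For covering, they are edges that the packing has missed.

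We may assume that $\eps<1$. Let $\eps'=\eps/24$, $q=\lceil8/\eps'\rceil\ge100$, $C=C(1/10)$ and $\beta=1/100$. Choose
\[1/d_0\ll\xi,\eta\ll1/q,1/C,\]
put $\gamma=\xi^2/2$, and let $G$ be as in Theorem~\ref{thm:packcover}.

\subsection{The packing result}

\begin{proof}[Proof of Theorem~\ref{thm:packcover}(i)]
We will find at least $(1-\eps')d/2$ edge-disjoint Hamilton cycles. Set
\[p=\frac{(q-1)^2}{q^3}\ge\frac{0.98}{q}\qquad\text{and}\qquad D=\frac{(q-2)pd}{3q}\le\frac{pd}{3}.\]

\begin{claim}\label{cl:split}
There are $3q$ edge-disjoint spanning subgraphs $H$ of $G$, each with a set $R\subset V(G)$, such that
\begin{enumerate}[label=\upshape\textbf{B\arabic*}]
\item\label{B1} $d_H(v,R)=pd\pm\xi^2d$ for all $v\in R$,
\item\label{B2} $d_H(v,R)=pd/(3q)\pm\xi^2d$ and $d_H(v,V(G)\setminus R)=D\pm\xi^2d$ for all $v\notin R$, and
\item\label{B3} $d_G(v,R)=d/q\pm\xi^2d$ for all $v\in V(G)$.
\end{enumerate}
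\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:split}]
Independently and uniformly, give each vertex a label in $[q]^3$ and each edge a colour in $[3]\times[q]$. For each $(i,j)\in[3]\times[q]$ we define one pair $(H,R)$. The set $R$ consists of the vertices whose label has $i$th coordinate $j$. The graph $H$ consists of the edges inside $R$ whose two labels agree in no other coordinate, and the edges of colour $(i,j)$ whose two labels agree in no coordinate at all. These graphs are edge-disjoint.

Given the label of $v$, each degree in~\ref{B1}--\ref{B3} is binomial with $d_G(v)$ trials. The success probabilities are $p$, $p/(3q)$, $D/d$ and $1/q$, respectively, so each mean is within $\gamma d=\xi^2d/2$ of its target. By Lemma~\ref{lem:hoeffding}, the event that some estimate fails at $v$ has probability exponentially small in $d$. It is mutually independent of the corresponding events at vertices of distance more than two from $v$, that is, of all but $O(d^2)$ of them. Lemma~\ref{lem:lll} proves the claim.
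\end{proof}

Fix one pair $(H,R)$. It suffices to find $D/2-3\xi d$ edge-disjoint Hamilton cycles in $H$, since
\[3q(D/2-3\xi d)\ge(1-4/q)d/2-9q\xi d\ge(1-\eps')d/2.\]
By~\ref{B3} we have $|R|\ge C$. Summing~\ref{B3} over all $v$ gives $(1-\gamma)d|R|\le(1/q+\xi^2)dn$, so $|R|\le1.01n/q$.

By~\ref{B2} and Theorem~\ref{thm:decomp}, the edges of $H-R$ can be partitioned into $h=\lfloor D/2+\xi^2d\rfloor$ linear forests $L_1,\dots,L_h$, each with vertex set $V(G)\setminus R$. Every $v\notin R$ satisfies
\begin{equation}\label{eq:deficiency}
\sum_{i\in[h]}\big(2-d_{L_i}(v)\big)\le2h-(D-\xi^2d)\le3\xi^2d.
\end{equation}
Summing over $v$, we see that at most $3\xi d$ of the forests have more than $\xi n$ vertices of degree less than two. Discard these. At least $D/2-3\xi d$ forests remain, and we complete them in turn to Hamilton cycles, using previously unused edges of $H$ that meet $R$.

Let $L$ be the next forest and let $Z$ be its set of vertices of degree less than two. Let $F$ consist of the pairs of ends of its paths of positive length. Let $G'$ be the graph on $R\cup Z$ formed by the unused edges of $H$ that are inside $R$ or join $R$ to $Z$. Its order $n'$ satisfies $C\le n'\le1.02n/q$.

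The completion of an earlier forest $L_i$ used two edges at each vertex of $R$, and exactly $2-d_{L_i}(v)$ edges from each $v\notin R$ to $R$. Hence~\ref{B1}, \ref{B2} and~\eqref{eq:deficiency} give
\begin{align*}
d_{G'}(v,R)&\ge pd-\xi^2d-2h\ge0.65d/q&&\text{for }v\in R,\\
d_{G'}(v,R)&\ge pd/(3q)-4\xi^2d\ge d/(4q^2)&&\text{for }v\in Z.
\end{align*}
Let $X\subset R\cup Z$ and $T=\Gamma_{G'}(X)\cap R$, and note that $T$ avoids $V(F)$. If $|X\cap R|\ge|X|/2$, then Lemma~\ref{lem:sparse}, applied in $G$ to $X\cap R$ and $T$, gives
\[|T|\ge\min\{C|X|,0.64n/q\}\ge\min\{C|X|,0.6n'\}.\]
Otherwise $|X|\le2|X\cap Z|\le2\xi n$, and the same lemma applied to $X\cap Z$ gives $|T|\ge\min\{C|X|,n/(5q^2)\}=C|X|$. By Theorem~\ref{thm:matching}, $G'+F$ has a Hamilton cycle containing $F$. Replacing each edge of $F$ by its path in $L$ gives the required completion of $L$.
\end{proof}

\subsection{The covering result}

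\begin{proof}[Proof of Theorem~\ref{thm:packcover}(ii)]
Take $\lceil(1-\eps')d/2\rceil\le d/2$ of the edge-disjoint Hamilton cycles found above. The uncovered edges form a graph of maximum degree at most $(\eps'+\gamma)d\le2\eps'd$. By Theorem~\ref{thm:decomp}, they split into at most $3\eps'd$ matchings.

Split one such matching into four parts by assigning its edges independently and uniformly at random. The number of neighbours of a vertex $v$ covered by a given part is a sum of at most $2d$ independent variables in $[0,2]$, with mean at most $(1+\gamma)d/4$. By Lemma~\ref{lem:hoeffding}, the event that this number exceeds $0.3d$ for some part has probability exponentially small in $d$. The event is mutually independent of the corresponding events at vertices of distance more than three from $v$. So by Lemma~\ref{lem:lll}, we can choose the splitting so that, for each part $F$, every vertex has at least $0.65d$ neighbours outside $V(F)$.

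Lemma~\ref{lem:sparse} then gives $|\Gamma_G(X)\setminus V(F)|\ge\min\{C|X|,0.6n\}$ for all $X\subset V(G)$. By Theorem~\ref{thm:matching}, each part $F$ lies in a Hamilton cycle of $G$. Doing this for every matching, we cover $E(G)$ with at most $d/2+12\eps'd=(1+\eps)d/2$ Hamilton cycles.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alon} N.~Alon. The linear arboricity of graphs. \emph{Israel J. Math.} 62 (1988), 311--325.

\bibitem{AS} N.~Alon and J.~H. Spencer. \emph{The Probabilistic Method}. Fourth edition, Wiley, 2016.

\bibitem{BJ} D.~Brada\v{c} and O.~Janzer. Hamiltonicity of regular sublinear expanders. arXiv:2605.15043, 2026.

\bibitem{Dirac} G.~A. Dirac. Some theorems on abstract graphs. \emph{Proc. London Math. Soc.} (3) 2 (1952), 69--81.

\bibitem{Source} N.~Dragani\'c, J.~Kim, H.~Lee, D.~Munh\'a Correia, M.~Pavez-Sign\'e and B.~Sudakov. Hamilton cycles in pseudorandom graphs: resilience and approximate decompositions. arXiv preprint, July 2025.

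\bibitem{DMMPS} N.~Dragani\'c, R.~Montgomery, D.~Munh\'a Correia, A.~Pokrovskiy and B.~Sudakov. Hamiltonicity of expanders: optimal bounds and applications. arXiv:2402.06603, 2024.

\bibitem{FKL} A.~Ferber, G.~Kronenberg and E.~Long. Packing, counting and covering Hamilton cycles in random directed graphs. \emph{Israel J. Math.} 220 (2017), 57--87.

\bibitem{GKS} R.~Glebov, M.~Krivelevich and T.~Szab\'o. On covering expander graphs by Hamilton cycles. \emph{Random Structures Algorithms} 44 (2014), 183--200.

\bibitem{GMS} S.~Glock, D.~Munh\'a Correia and B.~Sudakov. Hamilton cycles in pseudorandom graphs. arXiv:2303.05356, 2023.

\bibitem{HKS} D.~Hefetz, M.~Krivelevich and T.~Szab\'o. Hamilton cycles in highly connected and expanding graphs. \emph{Combinatorica} 29 (2009), 547--568.

\bibitem{Hoeffding} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.} 58 (1963), 13--30.

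\bibitem{KS} M.~Krivelevich and B.~Sudakov. Sparse pseudo-random graphs are Hamiltonian. \emph{J. Graph Theory} 42 (2003), 17--33.

\bibitem{KSsurvey} M.~Krivelevich and B.~Sudakov. Pseudo-random graphs. In \emph{More Sets, Graphs and Numbers}, Bolyai Soc. Math. Stud. 15, Springer, 2006, 199--262.

\bibitem{LS} C.~Lee and B.~Sudakov. Dirac's theorem for random graphs. \emph{Random Structures Algorithms} 41 (2012), 293--305.

\bibitem{Muyesser} A.~M\"uyesser. Hamiltonicity of mildly pseudorandom regular graphs. arXiv:2609.35766, 2026.

\bibitem{Posa} L.~P\'osa. Hamiltonian circuits in random graphs. \emph{Discrete Math.} 14 (1976), 359--364.

\bibitem{SV} B.~Sudakov and V.~H. Vu. Local resilience of graphs. \emph{Random Structures Algorithms} 33 (2008), 409--433.

\bibitem{Vizing} V.~G. Vizing. On an estimate of the chromatic class of a $p$-graph. \emph{Diskret. Analiz} 3 (1964), 25--30.

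\end{thebibliography}

\end{document}
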